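\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ns}{\mathrm{ns}}
\newcommand{\Rhom}{\R\text{-}\mathrm{hom}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\cO{\mathcal O}
\def\cL{\mathcal L}
\def\cI{\mathcal I}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\bK{\mathbf K}

\begin{document}

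\title[Cycles with nonsingular real loci]{Cycles with nonsingular real loci\\ in and above the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all pairs $(c,d)$ such that, on every smooth projective real algebraic variety of dimension $c+d$, the Chow group of $d$-cycles is generated by subvarieties with nonsingular real loci. We also find all pairs such that the kernel of the Borel--Haefliger map is always generated by subvarieties with empty real loci. In both problems, the known range $d<c$ extends to infinitely many pairs with $d=c$ or $d=c+1$, and to no pair with $c\geq 2$ and $d\geq c+2$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $c+d$ over $\R$, with $c\geq 1$. This article is concerned with two subgroups
$$\CH_d(X)_{\varnothing}\subset\CH_d(X)_{\ns}\subset\CH_d(X).$$
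The first is generated by the closed integral subvarieties with no real points, and the second by those that are smooth along their real loci. Benoist \cite{Ben} showed that both are as large as they can be if $d<c$, and that this may fail if $d\geq c$. We determine the exact range of validity of both statements.

Our starting point is that, for $d\leq c+1$, a generic morphism from a $d$-dimensional variety to $X$ has at most a curve of double points. We show that the real ones can be cancelled, as in Whitney's trick, when two classes in $H^*(X(\R),\Z/2)$ vanish. Whether one can always make these classes vanish depends on the dyadic expansions of $c+1$ and $d+1$. We write $\alpha(m)$ for the sum of the dyadic digits of $m$.

\subsection{Chow groups}

Borel and Haefliger \cite[\S 5.17]{BH} asked whether algebraic cycles are equivalent to combinations of smooth subvarieties. For rational equivalence, this holds if $c=1$ by Bertini's theorem, if $d<c$ and $d\leq 3$ by Hironaka \cite{Hironaka}, and if $c=2$ and $d\leq 3$ by Kleiman \cite[Theorem 5.8]{Kleiman} (see \cite[\S 0.1]{Ben} for nonclosed fields).

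Benoist proved that $\CH_d(X)_{\ns}=\CH_d(X)$ whenever $d<c$ \cite[Theorem~0.1]{Ben}. Koll\'ar and Voisin \cite[Theorem 1.2]{KV} have since obtained subvarieties that are smooth everywhere, in the same range. On the negative side, Benoist gave examples with $\CH_d(X)_{\ns}\neq\CH_d(X)$ for all $d\geq c$ such that $\alpha(c+1)\geq 3$ \cite[Theorem 0.2]{Ben}. Our main theorem settles every other pair.

\begin{thm}[Theorems \ref{pos} and \ref{neg}]
\label{main1}
Fix $c\geq 1$ and $d\geq 0$. The equality $\CH_d(X)_{\ns}=\CH_d(X)$ holds for all smooth projective varieties $X$ of dimension $c+d$ over $\R$ if and only if one of the following conditions is satisfied:
\begin{enumerate}[(i)]
\item $c=1$ or $d<c$;
\item $d=c$ and $\alpha(c+1)\leq 2$;
\item $d=c+1$, and $c$ or $c+1$ is a power of $2$.
\end{enumerate}
\end{thm}

The first positive cases that are not covered by the results quoted above are
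$$(c,d)=(3,3),\ (3,4),\ (4,4),\ (4,5),\ (5,5),\ (7,7),\ (7,8),\ (8,8),\ (8,9),\ (9,9).$$
With no condition on dyadic expansions, we also show that $\CH_d(X)/\CH_d(X)_{\ns}$ is killed by $4$ when $d\leq c+1$.

Here is how the positive cases are proved. With a morphism $g:W\to X$ from a smooth projective variety of dimension $d$ are associated double point classes $\delta_r(g)\in\CH^{2c+r}(X)$. Up to sign, they are the Chow traces of Vishik's symmetric operations \cite{Vishik}, and they vanish if $g$ is an embedding. The heart of the article is a real converse to this fact (Theorem \ref{whitney}): if $c\geq 3$, if $c\leq d\leq c+1$, if $g$ is generic, and if the Borel--Haefliger classes of $\delta_0(g)$ and $\delta_1(g)$ vanish, then $g_*[W]\in\CH_d(X)_{\ns}$. This is an algebraic counterpart of the elimination of double points in differential topology \cite{Haefliger, HQ}. Its proof combines obstruction theory with a variant of the linkage method of \cite{Hironaka, Ben}.

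Generic morphisms are supplied by the theorem of Koll\'ar and Voisin that all cycles are flat push-forwards of products of divisors. To kill their double point classes, we add to them suitably moved copies of morphisms $Z\times V\to Z\subset X$, where $\dim(Z)\leq 1$ and the top Segre number of $V$ is not divisible by $4$. Such a variety $V$ exists in dimension $e\geq 1$ exactly when $\alpha(e+1)\leq 2$, by Rees and Thomas \cite[Theorem 3]{RT}. The congruence behind Benoist's counterexamples is thus the only source of failure in the middle dimension.

\subsection{The kernel of the Borel--Haefliger map}

The group $\CH_d(X)_{\varnothing}$ lies in the kernel $\CH_d(X)_{\Rhom}$ of the Borel--Haefliger map $\cl_{\R}:\CH_d(X)\to H_d(X(\R),\Z/2)$. Equality holds if $c=1$ by Br\"ocker \cite{Brocker}, and if $d<c$ by \cite[Theorem 0.4]{Ben}. For $d\geq c$, there are counterexamples due to Kucharz \cite[Theorem 1.1]{Kucharz} when $c$ is even, and to Benoist \cite[Theorem 0.5]{Ben} whenever $c+1$ is not a power of $2$. We treat the remaining codimensions $c=3,7,15,\dots$.

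\begin{thm}[Theorems \ref{posempty} and \ref{neg}]
\label{main2}
Fix $c\geq 1$ and $d\geq 0$. The equality $\CH_d(X)_{\varnothing}=\CH_d(X)_{\Rhom}$ holds for all smooth projective varieties $X$ of dimension $c+d$ over $\R$ if and only if $c=1$, or $d<c$, or $c+1$ is a power of $2$ and $d\leq c+1$.
\end{thm}

The new counterexamples needed for Theorems \ref{main1} and \ref{main2} are of two kinds. For $d=c+1$, we use a homology class of a Stiefel manifold that no submanifold represents (compare with the example on $\mathrm{Sp}(2)$ in \cite{BHK}). For $d=c+2$, we restrict cohomology classes from $X(\C)$ to $X(\R)$. That idea has been used by Akbulut and King \cite{AKtr} and was recently developed by Banecki \cite{Banecki}. In even codimension, we combine it with a formula of Mahowald and Massey \cite{Massey}.

Our positive results give no control on singularities at nonreal points. They rely on the Stone--Weierstrass theorem and, unlike \cite[Theorem 0.1]{Ben}, are not claimed over other real closed fields.

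\subsection{Structure of the article}

Double point classes are studied in \S\ref{secdouble}, and the Whitney trick is proved in \S\ref{secwhitney}. The positive results follow in \S\ref{secpos}. The counterexamples are built in \S\ref{secneg}, where the proofs of Theorems \ref{main1} and \ref{main2} are completed.

\subsection{Notation and conventions}

Varieties are separated schemes of finite type over $\R$. Smooth varieties have pure dimension but may be disconnected. Throughout, $X$ is a smooth projective variety of dimension $n=c+d$. We set $M:=X(\R)$ and $G:=\mathrm{Gal}(\C/\R)$. A scheme of positive dimension has infinite length.

Homology and cohomology have coefficients in $\Z/2$ unless otherwise indicated. We view $\cl_{\R}$ as a ring morphism $\CH^*(X)\to H^*(M)$. It commutes with pull-backs and proper push-forwards, and sends Chern classes to Stiefel--Whitney classes (\cite{BH}, see also \cite[\S 1.6.2]{BW}). The same letter denotes an algebraic vector bundle and the real vector bundle that it induces on the real locus.

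A continuous map is \textit{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and onto on $\pi_k$. By transversality, the inclusion in a semialgebraic manifold of the complement of a closed semialgebraic subset of codimension $\geq k$ is $(k-1)$-connected.

\section{Double point classes}
\label{secdouble}

The classes considered in this section are due to Vishik \cite{Vishik}, and Lemmas \ref{formulas}~(i) and \ref{product} are instances of his formulas. We give direct proofs of what we need.

\subsection{Hilbert squares}
\label{hilb}

Let $P$ be a smooth projective variety. The Hilbert scheme $P^{[2]}$ of its subschemes of length $2$ is smooth and projective of dimension $2\dim(P)$. A vector bundle $E$ on $P$ induces a vector bundle $E^{[2]}$ on $P^{[2]}$, with fiber $H^0(\xi,E|_{\xi})$ at $\xi$. This construction is exact in $E$. We define the line bundle $\cL:=\cO^{[2]}/\cO$ and set $\ell:=c_1(\cL)$. These objects are compatible with closed embeddings of smooth varieties. We will use the following two facts.

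(a) Let $W\subset P$ be the zero scheme of a section $s$ of $E$ that is transverse to zero. Then $W^{[2]}$ is the zero scheme of the induced section $s^{[2]}$ of $E^{[2]}$. As $W^{[2]}$ is smooth of the expected dimension, $s^{[2]}$ is also transverse to zero.

(b) The closed embedding $\iota:X\times P^{[2]}\to (X\times P)^{[2]}$ given by $(x,\xi)\mapsto\{x\}\times\xi$ has normal bundle $T_X\boxtimes\cL$, functorially in $X$. Indeed, the tangent space of the target at $\{x\}\times\xi$ is $(T_xX\otimes H^0(\xi,\cO_\xi))\oplus T_{\xi}P^{[2]}$.

\subsection{The classes $\delta_r$}

Let $g:W\to X$ be a morphism, with $W$ smooth projective of dimension $d$. Choose a closed embedding of $W$ in a smooth projective variety~$P$. Together with $g$, it embeds $W$ in $X\times P$. The scheme $D(g):=\iota^{-1}(W^{[2]})$ parametrizes the subschemes of length $2$ of the fibers of $g$. For $r\geq 0$, define
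$$\delta_r(g):=\pr_{X*}(\ell^r\cdot\iota^*[W^{[2]}])\in\CH_{d-c-r}(X)=\CH^{2c+r}(X).$$
This class does not depend on $P$. Indeed, $(X\times W)^{[2]}$ and $X\times P^{[2]}$ meet in $(X\times P)^{[2]}$ along $X\times W^{[2]}$, which is smooth of the expected dimension. So $\iota^*[W^{[2]}]$ is the push-forward of the class obtained with $P=W$.

Let $\varphi:Q\to X$ be a morphism from a smooth projective variety, and let $E$ be a vector bundle of rank $m=\dim(Q)-d$ on $Q$. Embedding $Q$ in $X\times Q$ by the graph of $\varphi$, we set
$$\delta_r(\varphi,E):=\pr_{X*}(\ell^r\cdot c_{2m}(E^{[2]})\cdot\iota^*[Q^{[2]}])\in\CH^{2c+r}(X).$$

\begin{lem}
\label{formulas}
\begin{enumerate}[(i)]
\item For $g:W\to X$ and $g':W'\to X$ as above, one has
$$\delta_0(g\sqcup g')=\delta_0(g)+\delta_0(g')+g_*[W]\cdot g'_*[W'],\qquad\delta_1(g\sqcup g')=\delta_1(g)+\delta_1(g').$$
\item If $W\subset Q$ is the zero scheme of a section of $E$ transverse to zero, then $\delta_r(\varphi|_W)=\delta_r(\varphi,E)$.
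\item If $A$ is a line bundle on $Q$ and $k\gg0$, then $\delta_r(\varphi,E\otimes A^{\otimes 2^k})\equiv\delta_r(\varphi,E)\pmod 2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take $P=W\sqcup W'$. Then $(X\times P)^{[2]}$ is the disjoint union of $(X\times W)^{[2]}$, of $(X\times W')^{[2]}$ and of $(X\times W)\times(X\times W')$. On the last piece, $\cL$ is trivial and $\iota$ is a base change of the diagonal of $X$. The formulas follow.

Assertion (ii) results from \S\ref{hilb}~(a), with $P=Q$.

For (iii), fix $a$ such that $2^a>2\dim(Q)$. As $[A]-1$ is nilpotent in $K_0(Q)$, the binomial formula shows that $[A]^{2^k}-1$ is divisible by $2^a$ for $k\gg0$. Hence $[(E\otimes A^{\otimes 2^k})^{[2]}]=[E^{[2]}]+2^a\kappa$ for some $\kappa\in K_0(Q^{[2]})$. One concludes because the total Chern class of $\kappa$ satisfies $c(\kappa)^{2^a}\equiv 1\pmod 2$.
\end{proof}

\subsection{The Rost number}

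Let $V$ be a smooth projective variety of dimension $e\geq 1$, and let $\eta(V)$ be the degree of $\ell^{2e}$ on $V^{[2]}$. The blow-up of the diagonal of $V\times V$ is a double cover of $V^{[2]}$, on which $\cL$ pulls back to the ideal of the exceptional divisor. Therefore
\begin{equation}
\label{segre}
2\eta(V)=\pm\deg c_e(-T_V).
\end{equation}
Up to sign, $\eta(V)$ is the number that appears in Rost's degree formula.

\begin{lem}
\label{product}
Let $i:Z\hookrightarrow X$ be a smooth closed subvariety of dimension $d-e$, with normal bundle $\cN$. Let $g:Z\times V\to X$ be the projection followed by $i$. Then
$$\delta_r(g)=\eta(V)\cdot i_*c_{c+r-e}(\cN).$$
In particular, $\delta_r(g)=0$ if $e>c+r$, and $\delta_r(g)=\eta(V)[Z]$ if $e=c+r$.
\end{lem}

\begin{proof}
The scheme $D(g)=Z\times V^{[2]}$ is smooth. By \S\ref{hilb}~(b), its normal bundle in $(Z\times V)^{[2]}$ is $T_Z\boxtimes\cL$, so that the excess bundle is $\cN\boxtimes\cL$, of rank $c+e$. By \cite[Theorem 6.3]{Fulton}, the class $\delta_r(g)$ is the push-forward of
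$\ell^r\sum_k c_k(\cN)\,\ell^{c+e-k}$ from $Z\times V^{[2]}$. Only the term in $\ell^{2e}$ contributes.
\end{proof}

The next computation is classical (compare with \cite{RT}).

\begin{lem}
\label{odd}
Let $e\geq 1$ be such that $\alpha(e+1)\leq 2$. There is a smooth projective variety $V$ of dimension $e$ with $\eta(V)$ odd. If $e+1$ is a power of $2$, one may require that $V(\R)=\varnothing$.
\end{lem}

\begin{proof}
We use (\ref{segre}). If $e+1$ is a power of $2$, take for $V$ the smooth quadric with no real points. Denoting by $x$ the hyperplane class, one has $c(-T_V)=(1+2x)(1+x)^{-e-2}$. So $\eta(V)\equiv\binom{2e+1}{e}\equiv 1\pmod 2$.

If $e$ is a power of $2$, take $V=\P^e$. Then $2\eta(V)=\pm\binom{2e}{e}\equiv 2\pmod 4$.

In the remaining cases, $e+1=p+q$, where $p,q\geq 2$ are powers of $2$. Take a smooth hypersurface $V\subset\P^p\times\P^q$ of bidegree $(1,1)$. Then $\pm2\eta(V)$ is the coefficient of $x^py^q$ in $(x+y)(1+x+y)(1+x)^{-p-1}(1+y)^{-q-1}$. This coefficient is
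$$a_1b_0+a_0b_1+a_2b_0+2a_1b_1+a_0b_2,$$
where $a_k=(-1)^{k}\binom{2p-k}{p}$ and $b_k=(-1)^{k}\binom{2q-k}{q}$. As $a_0\equiv b_0\equiv 2\pmod 4$ and $a_1,a_2,b_1,b_2$ are odd, each of the five terms is congruent to $2$ modulo $4$.
\end{proof}

\section{A Whitney trick for real algebraic cycles}
\label{secwhitney}

In \S\S\ref{secwhitney}--\ref{secpos}, we assume that $c\geq 3$ and that $d\in\{c,c+1\}$.

\subsection{Main statement}

Let $W$ be a smooth projective variety of dimension $d$. We say that $g:W\to X$ is \textit{generic} if $\dim D(g)\leq 1$. A generic morphism is finite, since a curve in one of its fibers would give rise to a surface in $D(g)$. We let $\Delta\subset X$ be the image of $D(g)$. It is the locus where the fibers of $g$ have length $\geq 2$, and $g$ is a closed embedding over $X\setminus\Delta$.

\begin{thm}
\label{whitney}
Let $g:W\to X$ be a generic morphism.
\begin{enumerate}[(I)]
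\item If $\cl_{\R}(\delta_0(g))=0$ and $\cl_{\R}(\delta_1(g))=0$, then $g_*[W]\in\CH_d(X)_{\ns}$.
\item If $c$ is odd, $W(\R)=\varnothing$ and $\cl_{\R}(\delta_0(g))=0$, then $g_*[W]\in\CH_d(X)_{\varnothing}$.
\end{enumerate}
\end{thm}

The two assertions are proved together, and we refer to them as cases (I) and~(II). We will describe the fibers of $g$, over a suitable compact subset $K$ of $M$, as the zero schemes of sections of a fixed vector bundle (\S\ref{parequations}). Obstruction theory, based on \S\ref{parF}, replaces this family of sections by a continuous family of sections with at most one zero. The new family is made algebraic in \S\ref{paralg}.

\subsection{Sections with at most one zero}
\label{parF}

Fix $N\geq 4$. In case (I), set $P:=\P^N$. In case (II), let $P\subset\P^{N+1}$ be the quadric defined by the sum of the squares of the coordinates. Let $E$ be a direct sum of $N+c$ line bundles $\cO_P(m_k)$ with $m_k\geq 2$, such that
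\begin{equation}
\label{parity}
c_1(E)-c_1(T_P)\ \text{ is an odd multiple of }\ c_1(\cO_P(1)).
\end{equation}
View $\Gamma:=H^0(P,E)$ as an affine space. Let $Z(s)\subset P$ be the zero scheme of $s\in\Gamma$, and consider the open set
$$F:=\{s\in\Gamma(\R)\mid Z(s)\text{ has length}\leq 1\}.$$

Let $H$ be the compact manifold $P^{[2]}(\R)$, and set $t:=w_1(\cL)\in H^1(H)$. The tautological section $(s,\xi)\mapsto s|_\xi$ of $E^{[2]}$ on $\Gamma(\R)\times H$ does not vanish on $F\times H$. It thus has a relative Euler class $\epsilon\in H^{2N+2c}(\Gamma(\R)\times H,F\times H)$. Integrating $t^r\epsilon$ along $H$ gives a class
$$v_r\in H^{2c+r}(\Gamma(\R),F).$$
It is the coboundary of a unique class $u_r\in H^{2c+r-1}(F)$. Define
\begin{alignat*}{3}
\bK&:=K(\Z/2,2c-1)\times K(\Z/2,2c),&\qquad u&:=(u_0,u_1)&\qquad&\text{in case (I)},\\
\bK&:=K(\Z/2,2c-1),& u&:=u_0&&\text{in case (II)}.
\end{alignat*}

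We first study the virtual bundle $\nu:=E^{[2]}-T_H$ on $H$, which has rank $2c$.

\begin{lem}
\label{lemH}
The manifold $H$ is connected and $\pi_1(H)$ is a finite $2$-group. Moreover:
\begin{enumerate}[(i)]
\item In case (I), the classes $w_1(\nu)$ and $t$ form a basis of $H^1(H)$, and the classes $w_2(\nu)$ and $t^2+tw_1(\nu)$ are linearly independent.
\item In case (II), the class $w_1(\nu)$ is a basis of $H^1(H)$, and $w_2(\nu)\neq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (I), a subscheme of length $2$ is given by a line and by a quadratic form on it, up to scalar. So $H$ is the projectivization of a rank $3$ bundle on the Grassmannian of $2$-planes in $\R^{N+1}$. It follows that $H$ is connected, that $\pi_1(H)$ has order dividing $4$, and that $H^*(H)$ agrees in degrees $\leq 2$ with a polynomial ring on generators of degrees $1$, $1$ and $2$. In particular, $\dim H^1(H)=2$, and the product of two nonzero classes of degree $1$ is nonzero.

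Let $C\subset P(\R)\times P(\R)$ be the complement of the diagonal. Since $N\geq 4$, the ring $H^*(C)$ agrees in degrees $\leq 2$ with the polynomial ring on the two hyperplane classes $x_1$ and $x_2$. The map $C\to H$ is a connected double cover of its image, with class $t$. Hence $t\neq 0$, and $t$ pulls back to $0$ on $C$. The pull-back of $\nu$ is the sum of the two pull-backs of $E-T_P$. By (\ref{parity}), the classes $w_1(\nu)$ and $w_2(\nu)$ therefore pull back to $x_1+x_2$ and to $x_1x_2+a(x_1^2+x_2^2)$ for some $a\in\Z/2$. Both are nonzero. So $w_1(\nu)$ and $t$ are independent. The class $t(t+w_1(\nu))$ is then nonzero and pulls back to $0$, which makes it independent of $w_2(\nu)$.

In case (II), one has $H=P(\C)/G$. As $P(\C)$ is simply connected, $\pi_1(H)=\Z/2$. The pull-back of $\nu$ to $P(\C)$ underlies the complex virtual bundle $E-T_P$ of rank $c$, on which $G$ acts antilinearly. As $c$ is odd, $w_1(\nu)\neq 0$. Finally, $w_2(\nu)$ pulls back to $c_1(E-T_P)$ modulo $2$, which is nonzero by (\ref{parity}).
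\end{proof}

\begin{prop}
\label{connected}
The map $u:F\to\bK$ is $(2c+1)$-connected.
\end{prop}

\begin{proof}
Since $m_k\geq 2$, a subscheme of $P$ of length $l\leq 3$ imposes $l(N+c)$ independent conditions on $\Gamma$. So $\cV:=\{(s,\xi)\in\Gamma\times P^{[2]}\mid\xi\subset Z(s)\}$ is a vector bundle over $P^{[2]}$, and $\dim(\cV)=\dim(\Gamma)-2c$.

Let $\Gamma_3\subset\Gamma$ be the closed set where $Z(s)$ has length $\geq 3$, and let $\cV_3\subset\cV$ be its inverse image. If $(s,\xi)\in\cV_3(\C)$, then $Z(s)$ contains a subscheme $\xi'\supset\xi$ of length~$3$. For fixed $\xi$, these $\xi'$ correspond to the quotients of length $1$ of the ideal of $\xi$. As this ideal is locally generated by $N$ elements, they form a family of dimension $N$. Each of them imposes $N+c$ further conditions on $s$. Hence $\cV_3$ has codimension $\geq c$ in~$\cV$, and $\Gamma_3$ has codimension $\geq 3c$ in $\Gamma$.

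It follows that $F$ is $(2c-2)$-connected and that $\Gamma':=\Gamma(\R)\setminus\Gamma_3(\R)$ is $(3c-2)$-connected. Note that $3c-2\geq 2c+1$. The morphism $\cV\setminus\cV_3\to\Gamma\setminus\Gamma_3$ is a proper monomorphism, hence a closed embedding. It identifies $\cV(\R)\setminus\cV_3(\R)$ with $\Sigma:=\Gamma'\setminus F$. Thus $\Sigma$ is a closed submanifold of codimension $2c$ of $\Gamma'$, whose normal bundle is stably the pull-back of $\nu$. As $c\geq 3$, the projection $\Sigma\to H$ is $2$-connected. It is therefore bijective on $\pi_1$ and on $H^1$, and injective on $H^2$.

Let $\Z_\nu$ be the orientation local system of $\nu$, which is nontrivial by Lemma \ref{lemH}. For $i\in\{0,1\}$, the Thom isomorphism gives
$$H_{2c-1+i}(F,\Z)\simeq H_{2c+i}(\Gamma',F;\Z)\simeq H_i(\Sigma,\Z_\nu)\simeq H_i(\pi_1(H),\Z_\nu).$$
These are finite $2$-groups.

Let $\tau\in H^{2c}(\Gamma',F)$ be the Thom class. Consider the coboundary map
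$$H^{2c-1+i}(F)\to H^{2c+i}(\Gamma',F)=H^i(\Sigma)\cdot\tau.$$
It is bijective for $i\in\{0,1\}$ and it commutes with Steenrod squares. It sends $u_r$ to $t^r\tau$, because the tautological section of $E^{[2]}$ on $\Gamma'\times H$ vanishes transversally along~$\Sigma$. Since $\Sq(\tau)=w(\nu)\tau$, it also sends
$$\Sq^1u_0\mapsto w_1(\nu)\tau,\qquad\Sq^2u_0\mapsto w_2(\nu)\tau,\qquad\Sq^1u_1\mapsto(t^2+tw_1(\nu))\tau.$$
In case (I), if $\kappa_0$ and $\kappa_1$ are the fundamental classes of the two factors of $\bK$, a basis of $\widetilde H^*(\bK)$ in degrees $\leq 2c+1$ is given by $\kappa_0$, $\Sq^1\kappa_0$, $\kappa_1$, $\Sq^2\kappa_0$, $\Sq^1\kappa_1$. In case (II), one omits the classes that involve $\kappa_1$. In both cases, Lemma \ref{lemH} shows that $u^*:H^i(\bK)\to H^i(F)$ is bijective for $i\leq 2c$ and injective for $i=2c+1$.

For $i\leq 2c+1$, the finitely generated groups $H_i(\bK,F;\Z)$ are therefore finite of odd order. They are also $2$-groups, since $\widetilde H_i(\bK,\Z)$ and $\widetilde H_{i-1}(F,\Z)$ are. So they vanish, and the relative Hurewicz theorem applies.
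\end{proof}

\subsection{Equations along a $2$-complex}
\label{parequations}

Let $g:W\to X$ be as in Theorem \ref{whitney}. We may assume that $X$ is connected and that $M\neq\varnothing$. We begin by embedding $W$ in a variety $P$ as in \S\ref{parF}.

In case (I), choose a closed embedding $W\subset\P^N$ with $N\geq 4$ such that
\begin{equation}
\label{embedding}
c_1(\cO_P(1))|_W\equiv c_1(g^*T_X-T_W)\pmod{2\,\CH^1(W)}.
\end{equation}

In case (II), embed $W$ in a projective space and let $\sigma$ be the sum of the squares of the coordinates. The affine variety $W\cap\{\sigma\neq0\}$ has no real points, so $-1$ is a sum of squares of regular functions on it (real Nullstellensatz, see \cite[\S 4.1]{BCR}). Clearing denominators gives a relation $\sigma^{2k}+\sum b_l^2=0$ on $W$, where $k\geq 1$ and the $b_l$ are forms of degree $2k$. Now $\sigma^{2k}$ is the sum of the squares of suitable positive multiples of all the monomials of degree $2k$. These forms and the $b_l$ embed $W$ in a quadric $P$ of the required kind. Adding zero coordinates ensures that $N\geq 4$.

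Let $U\subset X$ be an affine open subset containing $M$, such as the complement of an ample hypersurface with no real points. Let $\cI$ be the ideal sheaf of $W_U:=g^{-1}(U)$ in $U\times P$. Choose $E$ as in \S\ref{parF}, with the $m_k$ so large that $\cI^2\otimes E$ is globally generated and $H^1(U\times P,\cI^2\otimes E)=0$. The rank of $E$ equals that of the normal bundle $\cN$ of $W$ in $X\times P$. We view a section $f$ of $E$ on $U\times P$ as a morphism $f:U\to\Gamma$, and we let $\langle f\rangle$ be the ideal sheaf of its zero scheme.

Fix a semialgebraic triangulation of $M$ in which $\Delta(\R)$ and the real locus of $g(W)$ are subcomplexes \cite[Theorem 9.2.1]{BCR}. Let $M_1$ be its $1$-skeleton. Let $K_0$ be the union, over the $n$-simplices, of the cones over their $1$-skeleta with vertices their barycenters. This compact polyhedron of dimension $2$ has the following properties.
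\begin{enumerate}[(K1)]
\item One has $\Delta(\R)\subset K_0$ and $K_0\cap g(W)\subset M_1$.
\item The maps $H_i(K_0)\to H_i(M)$ are bijective for $i\leq 1$.
\end{enumerate}
Property (K1) holds because $\dim(\Delta)\leq 1$ and $g(W)$ meets no open $n$-simplex. Property (K2) holds because attaching the cones to $M_1$ leaves $H_0$ unchanged, and kills in $H_1(M_1)$ exactly the span of the boundaries of the triangles.

\begin{lem}
\label{equations}
There exist $f\in H^0(U\times P,\cI\otimes E)$ and $h\in\cO(U)$ such that $h\cI\subset\langle f\rangle$ and such that $h$ has no zero on $K_0$.
\end{lem}

\begin{proof}
Let $S\subset W(\C)$ be the inverse image of $K_0$. It is a compact $G$-stable semialgebraic set, of dimension $\leq 1$ by (K1) and since $g$ is finite. We triangulate it equivariantly. In case (II), its fixed locus $S^G$ is empty. In case (I), the real bundles $\cN$ and $E$ on the graph $S^G$ have the same rank, and the same $w_1$ by (\ref{parity}) and (\ref{embedding}). They are therefore isomorphic. In both cases, $S$ is obtained from $S^G$ by attaching free orbits of vertices and edges. Since $\mathrm{GL}_{N+c}(\C)$ is connected, we obtain a continuous $G$-equivariant isomorphism $\theta:\cN|_S\to E|_S$ of complex vector bundles.

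We approximate $\theta$ as in \cite[Theorem 8]{AKapp}. The variety $W_U$ is affine. For each $x\in K_0$, there is thus an algebraic section $\theta_x$ of $\cN^\vee\otimes E$ on $W_U$ that agrees with $\theta$ at the finitely many points above $x$. It is as close to $\theta$ as we wish above a small neighbourhood of $x$ in $K_0$. Combine finitely many $\theta_x$ by a partition of unity on~$K_0$, and approximate the partition by elements of $\cO(U)$. We get a section of $\cN^\vee\otimes E=\cI/\cI^2\otimes E$ that is an isomorphism at all points of $S$. It lifts to some $f_0\in H^0(U\times P,\cI\otimes E)$.

Let $\Lambda\subset H^0(U\times P,\cI^2\otimes E)$ be a finite-dimensional real vector space generating $\cI^2\otimes E$. For all $\lambda\in\Lambda$, the section $f_0+\lambda$ generates $\cI$ at the points of $S$, by Nakayama's lemma. Fix $x\in K_0$. Vanishing at a given complex point of $(\{x\}\times P)\setminus W$ imposes $N+c$ conditions on $\lambda\in\Lambda_{\C}$. The $\lambda\in\Lambda$ such that $f_0+\lambda$ vanishes at some such point hence form a semialgebraic set of codimension $\geq c$. As $\dim(K_0)=2<c$, there is a $\lambda$ that lies in none of these sets. Put $f:=f_0+\lambda$.

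The support of $\cI/\langle f\rangle$ has a closed image in $U$, which does not meet $K_0$. This image is the zero set of the annihilator of $\cI/\langle f\rangle$ in $\cO(U)$. Take for $h$ the sum of the squares of generators of this annihilator.
\end{proof}

\subsection{Changing the equations}
\label{paralg}

Fix $f$ and $h$ as in Lemma \ref{equations}. Over $U_h:=\{h\neq0\}$, the variety $W$ is the zero scheme of $f$. In particular, $Z(f(x))=g^{-1}(x)$ for $x\in U_h$. We will perturb $f$ by multiples of $h^2$. This is a form of double linkage: the part of the zero scheme that is residual to $W$ stays fixed while $W$ moves.

\begin{prop}
\label{algebraize}
Let $K\subset U_h(\R)$ be a compact set containing $K_0$, with frontier $\partial K$ in $M$. Suppose that there is a continuous map $f_1:K\to F$ equal to $f$ on $\partial K$. Then $g_*[W]$ belongs to $\CH_d(X)_{\ns}$ in case (I), and to $\CH_d(X)_{\varnothing}$ in case (II).
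\end{prop}

\begin{proof}
Let $\cW\subset U\times\Gamma\times P$ be the closure, with its reduced structure, of
$$\cW^\circ:=\{(x,s,p)\in U_h\times\Gamma\times P\mid (f(x)+h(x)^2s)(p)=0\}.$$
As $\cW^\circ$ is an affine bundle over $U_h\times P$, it is smooth and irreducible of dimension $d+\dim(\Gamma)$.

We first describe $\cW$ near a point $(x,0,p)$. Trivialize $E$ on a small affine neighbourhood of $(x,p)$ in $U\times P$. Let $a$ be a column of generators of $\cI$ there. We take $a=(1)$ if $(x,p)\notin W$, and we take $N+c$ generators otherwise. Since $h\cI\subset\langle f\rangle$, one has $ha=Bf$ for some matrix $B$ of regular functions. The identity
$$h\,(a+hBs)=B\,(f+h^2s)$$
shows that $a+hBs$ vanishes on $\cW^\circ$, hence on $\cW$. If $(x,p)\notin W$, we deduce that $(x,0,p)\notin\cW$. If $(x,p)\in W$, the scheme $\{a+hBs=0\}$ is smooth of dimension $d+\dim(\Gamma)$ and transverse to $\{s=0\}$ at $(x,0,p)$, because $W$ is smooth. It must then coincide with $\cW$ near this point, if this point lies in $\cW$.

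Consequently, $\cW$ is smooth along $\{s=0\}$ and transverse to it, and the intersection is $W'\cap W_U$ for some union $W'$ of connected components of $W$. The image in $X$ of any other component avoids $U_h$, hence avoids $\Delta(\R)$. This image is thus smooth along its real locus, and has no real points in case (II). So it is enough to deal with $g_*[W']$.

Let $\Omega\subset U\times\Gamma$ be the set of points whose fiber in $\cW$ has length $\leq 1$ and contains no singular point of $\cW$. As $\cW\to U\times\Gamma$ is proper, $\Omega$ is Zariski-open, and the restriction $\cW_\Omega\to\Omega$ is a closed embedding of a smooth variety. Define a continuous map $\gamma_0:M\to\Gamma(\R)$ by
$$\gamma_0:=(f_1-f)/h^2\ \text{ on }K,\qquad\gamma_0:=0\ \text{ on }M\setminus K.$$
Its graph lies in $\Omega(\R)$. Indeed, for $x\in K$, the fiber of $\cW$ over $(x,\gamma_0(x))$ is $Z(f_1(x))$ and lies in $\cW^\circ$. For $x\notin K$, it is contained in $g^{-1}(x)$, which has length $\leq 1$, and $\cW$ is smooth along it by the above.

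By the Stone--Weierstrass theorem, there is a morphism $\gamma:U\to\Gamma$ such that the open subset $U':=\{x\in U\mid (x,\gamma(x))\in\Omega\}$ contains $M$. Apply generic smoothness to the morphism $\cW_\Omega\to\Gamma$ given by $(x,s)\mapsto s-\gamma(x)$. After adding a small general constant to $\gamma$, we may thus assume that the graph of $\gamma$ is transverse to $\cW_\Omega$. Their intersection is a smooth closed subvariety $Y\subset U'$ of dimension $d$. In case (II), it has no real points since it maps to $P$.

Let $\omega\in\CH^c(U\times\Gamma)$ be the push-forward of $[\cW]$. By homotopy invariance, its pull-backs by the sections $0$ and $\gamma$ are equal in $\CH^c(U)$. The first is $g_*[W']|_U$, and the second restricts to $[Y]$ on $U'$. Let $\overline Y$ be the closure of $Y$ in $X$. By the localization exact sequence, $g_*[W']-[\overline Y]$ comes from $\CH_d(X\setminus U')$. As $X\setminus U'$ has no real points, the proposition follows.
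\end{proof}

\begin{proof}[Proof of Theorem \ref{whitney}]
Let $K\subset U_h(\R)$ be a small regular neighbourhood of $K_0$ in $M$. By (K1), the morphism $f$ induces a map of pairs $(K,\partial K)\to(\Gamma(\R),F)$. Excision and duality give
$$H^{2c+r}(K,\partial K)\simeq H^{2c+r}(M,M\setminus K_0)\simeq H_{d-c-r}(K_0).$$
Since $d-c\leq 1$, property (K2) shows that this group injects into $H^{2c+r}(M)$.

We claim that the image of $f^*v_r$ is $\cl_{\R}(\delta_r(g))$. Pull back by $\iota$ the Thom class of $W^{[2]}(\R)$ in $(X\times P)^{[2]}(\R)$. This gives a class on $M\times H$ with support in $\Delta(\R)\times H$. Multiplying it by $t^r$ and integrating along $H$ gives a lift of $\cl_{\R}(\delta_r(g))$ to $H^{2c+r}(M,M\setminus K_0)$. By \S\ref{hilb}~(a), which is a local statement, the section $f^{[2]}$ cuts out $W^{[2]}$ transversally in the open subset $(U_h\times P)^{[2]}$. On this subset, the Thom class is therefore the relative Euler class of $f^{[2]}$. Our lift thus restricts to $f^*v_r$ on $(K,\partial K)$, as claimed.

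The hypotheses now imply that $f^*v_0=0$, and that $f^*v_1=0$ in case (I). As $f^*v_r$ is the coboundary of $(f|_{\partial K})^*u_r$, the map $u\circ f|_{\partial K}:\partial K\to\bK$ extends to $K$. Since $\dim(K)=n\leq 2c+1$, Proposition \ref{connected} shows that $f|_{\partial K}$ extends to a continuous map $f_1:K\to F$. Proposition \ref{algebraize} then applies.
\end{proof}

\section{Smoothing along the real locus}
\label{secpos}

We now produce enough morphisms to which Theorem \ref{whitney} applies. Recall that $c\geq 3$ and $d\in\{c,c+1\}$.

\subsection{Flat push-forwards}

A \textit{presentation} of dimension $j$ is a pair $(\varphi,E)$, where $\varphi:Q\to X$ is a flat morphism from a smooth projective variety, and $E$ is a direct sum of $m=\dim(Q)-j$ very ample line bundles on $Q$. Its \textit{class} is $\varphi_*c_m(E)\in\CH_j(X)$. A \textit{general member} is the restriction of $\varphi$ to the zero scheme of a general section of $E$. This zero scheme is smooth of dimension $j$ by Bertini's theorem.

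Since every divisor class is a difference of very ample ones, \cite[Theorem 1.6]{KV} may be stated as follows. It holds over any field of characteristic $0$.

\begin{thm}[Koll\'ar--Voisin]
\label{KV}
The Chow groups of any smooth projective variety are generated by classes of presentations.
\end{thm}

\begin{cor}
\label{KVempty}
The group $\CH_d(X)_{\Rhom}$ is generated by the classes of the presentations of dimension $d$ such that $Q(\R)=\varnothing$.
\end{cor}

\begin{proof}
Push-forwards from varieties with no real points are killed by $\cl_{\R}$. Conversely, by Ischebeck and Sch\"ulting \cite[Main Theorem 4.3]{IS}, the group $\CH_d(X)_{\Rhom}$ is generated by integral subvarieties whose real points are not Zariski-dense. A resolution $W$ of such a subvariety has no real points. Apply Theorem \ref{KV} to the graph of $W\to X$ in $X\times W$, and compose with the flat projection $X\times W\to X$.
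\end{proof}

The next dimension count is that of \cite[Proposition 2.1]{KV}.

\begin{lem}
\label{general}
A general member $g:W\to X$ of a presentation of dimension $j$ satisfies $\dim D(g)\leq 2j-n$. If a morphism $W'\to X$ with $\dim(W')=j$ is given in advance, it also satisfies $\dim(W\times_XW')\leq 2j-n$.
\end{lem}

\begin{proof}
Set $q:=\dim(Q)$. The fibers of $\varphi$ have dimension $q-n$, so the reduced subschemes in $D(\varphi)$ form a family of dimension $\leq 2q-n$. By generic smoothness, the locus where the differential of $\varphi$ has rank $k$ has an image of dimension $\leq k$. This locus thus has dimension $\leq q-n+k$. It follows that the nonreduced subschemes in $D(\varphi)$ form a family of dimension $\leq (q-n+k)+(q-k-1)<2q-n$. As containing a given subscheme of length $2$ imposes $2(q-j)$ conditions on $W$, the first bound follows. For the second, note that $Q\times_XW'$ has dimension $\leq q-n+j$, and that we cut it with $q-j$ general members of base point free linear systems.
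\end{proof}

So a general member is an embedding if $j\leq 1$. If $j=d$, it is generic, and so is its disjoint union with any generic morphism given in advance.

\subsection{Correcting the double point classes}

\begin{prop}
\label{correct}
Let $0\leq r\leq d-c$ be such that $\alpha(c+r+1)\leq 2$, and let $g:W\to X$ be generic. There is a generic morphism $g':W'\to X$ such that:
\begin{enumerate}[(i)]
\item $\delta_r(g')\equiv 0\pmod 2$, and $\delta_0(g')\equiv\delta_0(g)\pmod 2$ if $r=1$;
\item $g'_*[W']=g_*[W]+2\beta$ for some $\beta\in\CH_d(X)$.
\end{enumerate}
If $c+r+1$ is a power of $2$ and $W(\R)=\varnothing$, one may require that $W'(\R)=\varnothing$ and that $\beta\in\CH_d(X)_{\Rhom}$.
\end{prop}

\begin{proof}
Let $V$ be the variety of dimension $c+r$ given by Lemma \ref{odd}. Let $(\varphi:Q\to X,E)$ be a presentation of dimension $d-c-r\leq 1$. Its general member is an embedding $Z\hookrightarrow X$. Let $\psi:Q\times V\to X$ be the flat morphism induced by~$\varphi$, and let $E$ also denote the pull-back of $E$ to $Q\times V$. Choose an ample line bundle $A$ on $Q\times V$ and $k\gg0$. Then $(\psi,E\otimes A^{\otimes 2^k})$ is a presentation of dimension~$d$. Let $g'':W''\to X$ be a general member of it. By Lemma \ref{general}, the morphism $g\sqcup g''$ is generic.

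The subvariety $Z\times V$ is the zero scheme of a transverse section of $E$, and $\psi_*[Z\times V]=0$. Hence $g''_*[W'']\in 2\,\psi_*\CH_d(Q\times V)$. By Lemma \ref{formulas}~(ii)--(iii), the double point classes of $g''$ and of $Z\times V\to X$ agree modulo $2$. Lemmas \ref{formulas}~(i) and~\ref{product} now give, modulo $2$,
$$\delta_r(g\sqcup g'')\equiv\delta_r(g)+[Z],\qquad\text{and}\qquad\delta_0(g\sqcup g'')\equiv\delta_0(g)\ \text{ if }r=1.$$
By Theorem \ref{KV}, the class $\delta_r(g)$ is congruent modulo $2$ to a sum of such classes $[Z]$. We obtain $g'$ by repeating the construction once for each of them. For the last assertion, choose $V$ with no real points.
\end{proof}

\subsection{Cycles of dimension $c$ and $c+1$}

\begin{thm}
\label{pos}
Assume that $c\geq 3$ and $d\in\{c,c+1\}$. The group $\CH_d(X)/\CH_d(X)_{\ns}$ is killed by $4$. It vanishes if $\alpha(c+1)\leq 2$ and $\alpha(d+1)\leq 2$.
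\end{thm}

\begin{proof}
Call this group $T$. Let $\beta$ be the class of a presentation $(\varphi,E)$ of dimension~$d$. By Theorem \ref{KV}, such classes generate $T$.

Let $g$ be the disjoint union of four general members of $(\varphi,E)$. It is generic by Lemma \ref{general}. By Lemma \ref{formulas}, the classes $\delta_0(g)=4\delta_0(\varphi,E)+6\beta^2$ and $\delta_1(g)=4\delta_1(\varphi,E)$ are divisible by $2$. Theorem \ref{whitney}~(I) shows that $4\beta\in\CH_d(X)_{\ns}$. Hence $4T=0$.

Suppose that $\alpha(c+1)\leq 2$ and $\alpha(d+1)\leq 2$. Apply Proposition \ref{correct} to a general member of $(\varphi,E)$ with $r=0$, and then again with $r=1$ if $d=c+1$. (If $d=c$, the class $\delta_1$ is zero for dimension reasons.) Theorem \ref{whitney}~(I) applies to the resulting morphism, so that $\beta\in\CH_d(X)_{\ns}+2\,\CH_d(X)$. Hence $T=2T=4T=0$.
\end{proof}

\begin{thm}
\label{posempty}
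Assume that $c\geq 3$ is odd and $d\in\{c,c+1\}$. The group $\CH_d(X)_{\Rhom}/\CH_d(X)_{\varnothing}$ is killed by $4$. It vanishes if $c+1$ is a power of $2$.
\end{thm}

\begin{proof}
Call this group $T$. By Corollary \ref{KVempty}, it is generated by the classes $\beta$ of presentations with $Q(\R)=\varnothing$. As above, Theorem \ref{whitney}~(II) applies to the union of four general members, so that $4T=0$. If $c+1$ is a power of $2$, apply the last assertion of Proposition \ref{correct}, with $r=0$, to one general member. Theorem \ref{whitney}~(II) then shows that $\beta\in\CH_d(X)_{\varnothing}+2\,\CH_d(X)_{\Rhom}$. Hence $T=2T=4T=0$.
\end{proof}

\section{Cycles with unavoidable real singularities}
\label{secneg}

We no longer restrict $c$ and $d$. After listing some constraints on subvarieties with nonsingular real loci (\S\ref{constraints}), we give three constructions of cycles that violate them (\S\S\ref{parstiefel}--\ref{partwo}).

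\subsection{Topological constraints}
\label{constraints}

Let $\cl_{\C}:\CH^k(X)\to H^{2k}(X(\C),\Z)$ be the complex cycle class map. For $k$ even, it lifts to a cycle class map with values in $H^{2k}_G(X(\C),\Z)$. The image of the class of $\beta$ in $H^{2k}_G(M)=\bigoplus_{i\leq 2k}H^i(M)$ has components $\cl_{\R}(\beta)$ in degree $k$ and $\cl_{\R}(\beta)^2$ in degree $2k$ (\cite{Krasnov}, see \cite[Theorem~1.18]{BW}). In particular, as in \cite{AKtr},
\begin{equation}
\label{square}
\cl_{\C}(\beta)|_M\equiv\cl_{\R}(\beta)^2\pmod 2.
\end{equation}

Let $Y\subset X$ be a closed integral subvariety of codimension $c$ that is smooth along $Y(\R)$. Let $i:Y(\R)\to M$ be the inclusion and let $\nu$ be its normal bundle. We write $w_k:=w_k(\nu)$, and $e(\nu)$ for the Euler class with twisted integral coefficients. Set
$$x:=\cl_{\R}([Y])=i_*1\qquad\text{and}\qquad z_k:=i_*(w_1^{2^k})\in H^{c+2^k}(M).$$
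Note that $z_0=\Sq^1x$.

\begin{lem}
\label{relations}
\begin{enumerate}[(i)]
\item One has $x\cdot z_0=i_*(w_1w_c)$ and $x\cdot z_1=z_0^2$.
\item For $l\geq 1$, one has $i_*(w_1w_{l-1})=\sum_{k\geq 0}\Sq^{l-2^k}z_k$.
\item If $c$ is odd, then $\ch(\cO_Y)|_M=0$ in $H^*(M,\Q)$.
\item If $c$ is even and $x$ lifts to an integral class of square zero, then
$$\cl_{\C}([Y])|_M=2\cdot i_*(w_1w_{c-1})\ \text{ in }H^{2c}(M,\Z/4),$$
where $2\,\cdot$ is induced by the inclusion $\Z/2\to\Z/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from the formula $i_*a\cdot i_*b=i_*(abw_c)$.

For (ii), note that $\Sq(\sum_kw_1^{2^k})=w_1$. As $\Sq(i_*a)=i_*(\Sq(a)w(\nu))$, we get $\Sq(\sum_kz_k)=i_*(w_1w(\nu))$. Take the component of degree $c+l$.

In a neighbourhood of $M$, the inclusion $j$ of $Y(\C)$ in $X(\C)$ is that of a complex submanifold. Its normal bundle restricts to $\nu\oplus\sqrt{-1}\,\nu$ on $Y(\R)$, and the first summand corresponds to the directions tangent to $M$. Its Thom class therefore restricts on $M$ to the product of the Thom class of $\nu$ and of $\pm e(\nu)$. So
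\begin{equation}
\label{excess}
(j_*a)|_M=\pm\, i_*(a|_{Y(\R)}\cdot e(\nu))
\end{equation}
for all classes $a$, with a sign that only depends on $c$. If $c$ is odd, then $2e(\nu)=0$. As $\ch(\cO_Y)$ is of the form $j_*a$ near $M$, by the Grothendieck--Riemann--Roch theorem, this proves (iii).

If $c$ is even, Massey's formula \cite{Massey} states that the Pontryagin square of the modulo $2$ Thom class of $\nu$ is $(e(\nu)+2\cdot w_1w_{c-1})\,\tau$, where $\tau$ is the twisted integral Thom class. The Pontryagin square of $x$ is thus $i_*e(\nu)+2\cdot i_*(w_1w_{c-1})\in H^{2c}(M,\Z/4)$. It vanishes under the hypothesis of (iv), and we conclude by (\ref{excess}).
\end{proof}

In \S\S\ref{parstiefel}--\ref{parsphere}, we start from an affine variety $X^\circ$ that is smooth along its compact real locus. We let $X$ be a smooth projective compactification of a smooth Zariski neighbourhood of $X^\circ(\R)$. Then $M=X^\circ(\R)$, as this set is both closed and dense in~$M$.

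\subsection{Stiefel manifolds}
\label{parstiefel}

\begin{prop}
\label{stiefel}
Assume that $c$ is odd, that $c+1$ is not a power of $2$, and that $d=c+1$. There exists $X$ such that $\CH_d(X)_{\ns}\neq\CH_d(X)$.
\end{prop}

\begin{proof}
Let $X^\circ$ be the variety of orthonormal pairs of vectors in $\R^{c+2}$. Then $M$ is the unit tangent bundle of $S^{c+1}$, which has Euler number $2$. So $H^*(M)$ has a basis $1,a,b,ab$, where $a$ has degree $c$ and $b=\Sq^1a$ is pulled back from $S^{c+1}$. In particular, $\Sq^cb=0$.

Let $e_1,e_2\in\R^{c+2}$ be orthonormal, and let $\rho_L$ be the reflection in the hyperplane orthogonal to a line $L$. The map $\P^{c+1}(\R)\to M$ given by $L\mapsto(\rho_L(e_1),\rho_L(e_2))$ comes from a rational map that is defined at all real points. Its first component has odd degree, since a unit vector $v\neq e_1$ has the single preimage $L=\R(e_1-v)$. The closure of the image of this rational map is therefore a $d$-cycle whose Borel--Haefliger class pairs nontrivially with $b$. This class must be $a$.

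It remains to see that $x=0$ for all $Y$ as in \S\ref{constraints}. Otherwise, $x=a$ and $z_0=b$. For $k\geq 1$, one has $z_k\in H^{c+2^k}(M)=0$ because $2^k\neq c+1$. Lemma \ref{relations}~(i)--(ii) gives $ab=i_*(w_1w_c)=\Sq^cb=0$, which is absurd.
\end{proof}

\subsection{Sphere bundles over $S^2$}
\label{parsphere}

\begin{prop}
\label{sphere}
Assume that $c\geq 3$ is odd or a power of $2$, and that $d=c+2$. There exist $X$ and $\beta\in\CH_d(X)_{\Rhom}$ such that $\beta\notin\CH_d(X)_{\ns}$.
\end{prop}

\begin{proof}
Let $B$ be the affine quadric $\{b_1^2+b_2^2+b_3^2=1\}$. Let $\lambda\subset\cO^2$ be the line bundle on $B_{\C}$ that is the image of the idempotent matrix
$$\frac12\begin{pmatrix}1+b_3&b_1-\sqrt{-1}\,b_2\\ b_1+\sqrt{-1}\,b_2&1-b_3\end{pmatrix}.$$
It restricts to the Hopf bundle on $B(\R)=S^2$. Set $\cE:=\lambda\oplus\cO^{c-1}\subset\cO^{c+1}$, and let $\overline{\cE}\subset\cO^{c+1}$ be the conjugate subbundle. Let $X^\circ$ be the real variety whose complex points are the
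$$(b,v,v',s)\quad\text{with }b\in B(\C),\ v\in\cE_b,\ v'\in\overline{\cE}_b,\ s\in\C\text{ and }\textstyle\sum_kv_kv'_k+s^2=1,$$
on which conjugation acts by $(b,v,v',s)\mapsto(\bar b,\bar v',\bar v,\bar s)$. It is smooth of dimension $2c+2$ along its real locus $M$, which is the unit sphere bundle of $\cE|_{S^2}\oplus\R$.

Let $\Pi\subset X_{\C}$ be the closure of $\{v=0,\ s=1\}$. Near $M$, it is smooth of codimension $c$ with normal bundle $\cE$, and it meets $M$ transversally along the section $\{s=1\}$ of $M\to S^2$. Let $y\in H^{2c}(M,\Z)$ be the restriction of the class of $\Pi$, and set $a:=c_1(\lambda)\in H^2(M,\Z)$. Then $1,a,y,ay$ is a basis of $H^*(M,\Z)$. As $y$ comes from the Thom class of $\cE|_{S^2}$, one has $\Sq^2y=ay$ modulo $2$, and $\ch(\cO_\Pi)|_M=y-\frac12ay$.

Let $\beta\in\CH^c(X)$ and $\kappa\in K_0(X)$ be the push-forwards of $[\Pi]$ and $[\cO_\Pi]$ by $X_{\C}\to X$. One has $\cl_{\R}(\beta)=0$. Over $\C$, these classes become the sums of the classes of $\Pi$ and of its conjugate. Since conjugation is antiholomorphic and fixes $M$ pointwise,
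\begin{equation}
\label{classes}
\cl_{\C}(\beta)|_M=(1+(-1)^c)\,y\qquad\text{and}\qquad\ch_{c+1}(\kappa)|_M=-\tfrac12(1-(-1)^c)\,ay.
\end{equation}
Suppose that $\beta=\sum_ln_l[Y_l]$, where the $Y_l$ are as in \S\ref{constraints}.

Assume first that $c$ is odd. By \cite[Example 15.1.5]{Fulton}, the class $\kappa-\sum_ln_l[\cO_{Y_l}]$ is an integral combination of structure sheaves of subvarieties of codimension $\geq c+1$. Its $\ch_{c+1}$ is thus equal to $\cl_{\C}(\beta')$ for some $\beta'\in\CH^{c+1}(X)$. By (\ref{classes}) and Lemma~\ref{relations}~(iii), one has $\cl_{\C}(\beta')|_M=-ay$. This contradicts (\ref{square}), because $\cl_{\R}(\beta')\in H^{c+1}(M)=0$.

Assume now that $c=2^m$ with $m\geq 2$, and let $Y$ be one of the $Y_l$. Then $x\in H^c(M)=0$. Since $c+2$ is not a power of $2$, the classes $z_k$ with $k\neq m$ also lie in vanishing groups. Lemma \ref{relations}~(ii) gives
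$$i_*(w_1w_{c-1})=z_m\qquad\text{and}\qquad\Sq^2z_m=i_*(w_1w_{c+1})=0,$$
as $\nu$ has rank $c$. But $\Sq^2$ is injective on $H^{2c}(M)$, so $z_m=0$. By Lemma \ref{relations}~(iv), the class $\cl_{\C}([Y])|_M$ is divisible by $4$. This contradicts the equality $\cl_{\C}(\beta)|_M=2y$ of (\ref{classes}).
\end{proof}

\subsection{Codimension $2$}
\label{partwo}

The next example is a real analogue of the complex examples of \cite{HRT} and \cite{BD}.

\begin{prop}
\label{two}
There exists $X$ of dimension $6$ such that $\CH_4(X)_{\ns}\neq\CH_4(X)$.
\end{prop}

\begin{proof}
Set $M_0:=S^2\times S^4$, and let $a\in H^2(M_0,\Z)$ and $y\in H^4(M_0,\Z)$ be generators. Let $\varepsilon=\varepsilon_1+\varepsilon_2\in KO(M_0)$ be the sum of the pull-backs of generators of $\widetilde{KO}(S^2)\simeq\Z/2$ and of $\widetilde{KO}(S^4)\simeq\Z$. Then $w_2(\varepsilon)=a$ modulo $2$, and $p_1(\varepsilon)=\pm2y$. Moreover, $\varepsilon^2=2\varepsilon_1\varepsilon_2=0$.

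Let $\Gr$ be the Grassmannian of $7$-planes in $\R^{14}$, with tautological bundle $\mathcal S$. Choose an embedding $M_0\subset\Gr(\R)$ such that $\mathcal S|_{M_0}$ has class $7+\varepsilon$. The tangent bundle of $\Gr(\R)$ has class $(7+\varepsilon)(7-\varepsilon)=49$ on $M_0$. The normal bundle of $M_0$ is therefore stably trivial, hence trivial since its rank is $43>6$. Choose a $\mathcal C^\infty$ map $\Gr(\R)\to\R^{43}$ that vanishes on $M_0$ and is a submersion along it. Approximate its components in the $\mathcal C^1$ topology by functions $s_k/\sigma^l$, where $\sigma$ is the sum of the squares of the Pl\"ucker coordinates and the $s_k\in H^0(\Gr,\cO(2l))$ are general. The $s_k$ define a smooth complete intersection $X\subset\Gr$ of dimension $6$. One connected component of $X(\R)$ is isotopic to $M_0$, and we identify it with $M_0$.

By the weak Lefschetz theorem, $H^k(\Gr(\C),\Z)\simeq H^k(X(\C),\Z)$ for $k\leq 5$. For $\beta\in\CH^2(X)$, there are thus unique integers $p(\beta)$ and $q(\beta)$ such that
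$$\beta':=\beta-p(\beta)c_2(\mathcal S)-q(\beta)c_1(\mathcal S)^2$$
is killed by $\cl_{\C}$. The groups $H^1(X(\C),\Z)$ and $H^3(X(\C),\Z)$ vanish. So does $H^2(G,H^2(X(\C),\Z))$, because $G$ acts by $-1$ on $H^2(X(\C),\Z)\simeq\Z$. By the Hochschild--Serre spectral sequence, the class of $\beta'$ in $H^4_G(X(\C),\Z)$ comes from $H^4(G,\Z)$. It has no component in $H^2(M)$, so that $\cl_{\R}(\beta')=0$. As $c_1(\mathcal S)$ restricts to a torsion class on $M_0$ and $H^1(M_0)=0$, we deduce that
$$\cl_{\C}(\beta)|_{M_0}=\pm2p(\beta)\,y\qquad\text{and}\qquad\cl_{\R}(\beta)|_{M_0}=p(\beta)\,a\pmod 2.$$

Let $Y$ be as in \S\ref{constraints}, and set $p:=p([Y])$. We apply Lemma \ref{relations} on the component $M_0$, where its proof works unchanged. There, $x=pa$, and assertion (iv) gives $z_1=py$ modulo $2$. Since $z_0\in H^3(M_0)=0$, assertion (i) gives $p^2ay=0$ in $H^6(M_0)$. So $p$ is even. As $p(c_2(\mathcal S))=1$, the class $c_2(\mathcal S)$ is not in $\CH_4(X)_{\ns}$.
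\end{proof}

\subsection{Conclusion}

\begin{thm}
\label{neg}
Let $d\geq c\geq 2$.
\begin{enumerate}[(i)]
\item If $d\geq c+2$, or $\alpha(c+1)\geq 3$, or $\alpha(d+1)\geq 3$, there exists a smooth projective variety $X$ of dimension $c+d$ such that $\CH_d(X)_{\ns}\neq\CH_d(X)$.
\item If $d\geq c+2$ or $\alpha(c+1)\geq 2$, there exists a smooth projective variety $X$ of dimension $c+d$ such that $\CH_d(X)_{\varnothing}\neq\CH_d(X)_{\Rhom}$.
\end{enumerate}
\end{thm}

\begin{proof}
As in \cite{Ben}, an example $(X,\beta)$ for $(c,d)$ gives the example $(X\times\P^1,\pr_X^*\beta)$ for $(c,d+1)$. Indeed, a subvariety of $X\times\P^1$ that is smooth along its real locus, or has no real points, keeps this property after restriction to the fiber over a general real point of $\P^1$.

If $\alpha(c+1)\geq 3$, assertion (i) is \cite[Theorem 0.2]{Ben}. Assume that $\alpha(c+1)\leq 2$. If $c$ or $c+1$ is a power of $2$, then $\alpha(c+2)\leq 2$, so the hypothesis of (i) forces $d\geq c+2$. We then use Proposition \ref{two} if $c=2$, and Proposition \ref{sphere} if $c\geq 3$. Otherwise $c$ is odd, the hypothesis of (i) forces $d\geq c+1$, and we use Proposition \ref{stiefel}.

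If $\alpha(c+1)\geq 2$, assertion (ii) is \cite[Theorem 0.5]{Ben}. Otherwise $c\geq 3$ is odd and $d\geq c+2$, and we use Proposition \ref{sphere}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
The inequalities $\alpha(c+1)\leq 2$ and $\alpha(c+2)\leq 2$ hold together if and only if $c$ or $c+1$ is a power of $2$. The conditions of both theorems are therefore necessary, by Theorem \ref{neg}.

In Theorem \ref{main1}, they are sufficient by Bertini's theorem if $c=1$, by \cite[Theorem~0.1]{Ben} if $d<c$, by \cite[Theorem 5.8]{Kleiman} if $c=2$ and $d\in\{2,3\}$, and by Theorem~\ref{pos} in all other cases. In Theorem \ref{main2}, they are sufficient by \cite{Brocker} if $c=1$, by \cite[Theorem 0.4]{Ben} if $d<c$, and by Theorem \ref{posempty} in all other cases.
\end{proof}

\end{document}
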